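\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Zl}{\overline{\mathbb Z}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fZ}{\mathfrak Z}\newcommand{\fS}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}

\newtheorem{theorem}{Theorem}
\newtheorem*{pro}{Proposition}
\newtheorem*{cor}{Corollary}
\swapnumbers
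\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{fact}[subsubsection]{Fact}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{exa}{Example}

\title{Integral Lubin--Tate theory and the nilpotent part of the Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a $p$-adic field and $\ell\neq p$. Dat showed that the integral cohomology of the Lubin--Tate tower realizes the mod $\ell$ Langlands correspondence for supercuspidal representations of $\GL_d(K)$. For elliptic representations, it realizes the semisimple part virtually. We give a non-virtual realization of the whole correspondence, nilpotent operator included, for every irreducible representation and every $\ell$. It takes place in the integral cohomology of spaces of chains of Lubin--Tate modifications, in the submodules generated by antisymmetrized powers of the Lefschetz operator.
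\end{abstract}

\tableofcontents

\section{Main results}

Let $K$ be a finite extension of $\mathbb Q_p$, with residue field $\mathbb F_q$ and Weil group $W$, and let $G=\GL_d(K)$. Fix a prime $\ell\ne p$, put $\Lambda=\Zl$, and choose $\sqrt q\in\Lambda$. The letter $C$ stands for $\Fl$ or $\Ql$. We normalize class field theory so that twisting by $\nu=|\det|$ corresponds to the Tate twist $(1)$.

We use the Langlands correspondence in Zelevinsky's normalization, which Vign\'eras \cite{V3} extended to $\Fl$; it is recalled in \ref{multiseg}. It attaches to an irreducible smooth $C$-representation $\pi$ of $G$ a semisimple $d$-dimensional representation $\sigma(\pi)$ of $W$ and a nilpotent operator $L(\pi):\sigma(\pi)(-1)\to\sigma(\pi)$. This pair, and hence $\pi$, is determined by the representations
\[
S_j(\pi):=\mathrm{im}\bigl(L(\pi)^j:\sigma(\pi)(-j)\to\sigma(\pi)\bigr),\qquad j\geq0 .
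\]

For supercuspidal $\pi$, Dat finds $\sigma(\pi)$ in the space of $G$-maps from the integral cohomology of the Lubin--Tate tower to $\pi$ \cite[Th\'eor\`eme 1]{D1}. For general $\pi$, he proves that the derived version $R_\pi$ of this space has Euler characteristic $\mathrm{LJ}(\pi)\otimes\sigma(\pi)$, where $\mathrm{LJ}$ is the Langlands--Jacquet transfer \cite[Th\'eor\`eme 2]{D1}. This formula is virtual, it does not see $L(\pi)$, and it reads $0=0$ unless $\pi$ is elliptic. Our aim is a realization without these three limitations.

Let $\Bun_d$ be the stack of rank $d$ bundles on the Fargues--Fontaine curve, and $D(\Bun_d)$ its category of $\Lambda$-sheaves \cite{FS}. We view a smooth representation of $G$ as a sheaf extended by zero from the open stratum of trivial bundles. We write $\cF|_1$ for the restriction of $\cF$ to that stratum. Consider the stack of inclusions $\cE_0\subset\cE$ whose cokernel is a line bundle on a divisor of degree one. With its projections $h_0$ and $h$, it defines the Hecke functor
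\[
T\cF:=h_!h_0^*\cF\,[d-1]\bigl(\tfrac{d-1}2\bigr).
\]
This is an object of $D(\Bun_d)$ with an action of $W$. The stalk of $T\pi$ at $\cO(1/d)$ is $R_\pi$.

The Chern class of $\cE/\cE_0$ gives the \emph{Lefschetz operator} $L:T\to T(1)[2]$, which on the tower is the operator introduced in \cite{D3}. We fix a generator of $\mathbb Z_\ell(1)$ and drop the twist. The iterate $T^r$ carries an action of $W^r\rtimes\fS_r$ and $r$ Lefschetz operators $L_1,\dots,L_r$. For $r\ge1$ and $j\ge0$ we put
\[
A_r:=\sum_{s\in\fS_r}\mathrm{sgn}(s)\,s,\qquad
\lambda_{r,j}:=A_r\circ L_1^j\cdots L_r^j:\ T^r\longrightarrow T^r[2rj].
\]
Let $T'$ be the right adjoint of $T$, given by the transposed correspondence. For a smooth $\Lambda$-representation $\Pi$ of $G$, set
\[
H_r^n(\Pi):=\cH^n\bigl((T'^{\,r}T^r\Pi)|_1\bigr).
\]
This is a representation of $G\times W^r$, with $W^r$ acting through $T^r$. By adjunction, $\lambda_{r,j}$ gives a functorial $G$-map $\lambda_\Pi:\Pi\to H_r^{2rj}(\Pi)$.

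For $\Pi=C_c^\infty(G,\Lambda)$, the group $H^n_r(\Pi)$ is, up to twist, $H_c^{n+2r(d-1)}(\cS_r,\Lambda)$. Here $\cS_r$ is the space of chains of modifications
\[
\cO^d=\cE_0\subset\cE_1\subset\dots\subset\cE_r\supset\dots\supset\cE_1'\supset\cE_0'=\cO^d .
\]
For example, the open part of $\cS_1$ where $\cE_1\simeq\cO(1/d)$ is the quotient of the square of the Lubin--Tate tower by the unit group of the division algebra.

\begin{defn}
Let $M_{r,j}\subset H_r^{2rj}(C_c^\infty(G,\Lambda))$ be the $\Lambda[G\times W^r]$-submodule generated by the image of $\lambda_{C_c^\infty(G,\Lambda)}$.
\end{defn}

\subsection{Modulo $\ell$}

We write $S[\tau]$ for the $\tau$-isotypic part of a semisimple representation $S$.

\begin{theorem}\label{thm1}
Let $\pi$ be any irreducible smooth $C$-representation of $G$, let $\tau_1,\dots,\tau_r$ be irreducible smooth $C$-representations of $W$, and let $j\geq 0$. The following are equivalent.
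\begin{enumerate}
\item[i)] $\Hom_{\Lambda[G\times W^r]}\bigl(M_{r,j},\ \pi\otimes\tau_1\otimes\dots\otimes\tau_r\bigr)\neq0$.
\item[ii)] Each irreducible $\tau$ occurs at most $\dim_C S_j(\pi)[\tau]$ times in the list $\tau_1,\dots,\tau_r$.
\end{enumerate}
\end{theorem}

\begin{cor}
The modules $M_{r,j}$ determine the pair $(\sigma(\pi),L(\pi))$ for every $\pi$. With the convention $\max\emptyset=0$, one has
\[
\dim_C S_j(\pi)[\tau]=\max\bigl\{r:\ \Hom_{\Lambda[G\times W^r]}(M_{r,j},\pi\otimes\tau^{\otimes r})\ne0\bigr\}.
\]
Moreover, an irreducible $\Fl$-representation $\pi$ is a quotient of the $\Lambda G$-module $M_{r,j}$ if $r\le\mathrm{rk}\,L(\pi)^j$. Otherwise it is not even a subquotient.
\end{cor}

Let us compare this with earlier work.
\begin{itemize}
\item The case $j=0$ only involves $\sigma(\pi)$. It is a variant of the construction of semisimple parameters by Fargues and Scholze \cite{FS}, and the unit $1\to T'T$ is V.~Lafforgue's creation operator. The new content is the case $j\ge1$.

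\item The idea that $L$ should account for $L(\pi)$ is due to Dat. He carried it out on $R_\pi$ for elliptic $\Ql$-representations \cite{D3}. Modulo $\ell$, he treated unipotent representations when $q$ has order $d$ \cite{D4}, and in the limit case $q\equiv1$, $\ell>d$ \cite{D5}. Theorem \ref{thm1} has no hypothesis on $\pi$, $\ell$, $q$ or $d$. Beyond elliptic representations, it seems to be new even for $C=\Ql$.

\item The price is the passage from the tower to the spaces $\cS_r$. Some enlargement is unavoidable, since $R_\pi=0$ for a principal series in general position. We make no claim about the Jordan type of $L$ on $R_\pi$ itself.

\item Zou's integral categorical correspondence \cite{Zo} covers parameters of Langlands--Shahidi type, for which $L(\pi)=0$. The results of Hansen and Mann \cite{HM} have coefficients in $\Ql$ and assume a compatibility with Eisenstein series. We use neither. We do use the classification of irreducible representations, the spectral action of \cite{FS}, and the $\ell$-adic results of Boyer \cite{Bo} and Dat \cite{D2,D3}.

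\item Unlike \cite{D1}, we assume that $K$ has characteristic zero, and we add nothing on the Jacquet--Langlands side. If $M_{r,j}$ is replaced by its image in cohomology with $\Fl$-coefficients, i) still implies ii), but we have not proved the converse.
\end{itemize}

\begin{exa}
Take $d=3$ and $q\equiv1 \bmod \ell$, as in the example of \cite{D1}, with $\ell>3$. The trivial representation, the quotient $\pi$ of $C^\infty(\mathbb P^2(K),\Fl)$ by the constants, and the Steinberg representation have the same semisimple parameter. The first is a quotient of $M_{2,1}$. The second is a quotient of $M_{1,1}$ and does not occur in $M_{2,1}$. The third occurs in neither.
\end{exa}

\subsection{On projective representations, and in general position}

The two implications of Theorem \ref{thm1} come from two more precise results. The first rests on the following property of the Gelfand--Graev representation $\Gamma_m$ of $\GL_m(K)$ over $\Lambda$, proved in \ref{whit}.

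\begin{pro}
The morphism $L:T\Gamma_m\to T\Gamma_m[2]$ is zero in $D(\Bun_m)$.
\end{pro}

Let $\cV_n$ be the tautological bundle on the $\Lambda$-stack of $n$-dimensional representations of $W$, and let $\fZ_n$ be the ring of functions on this stack. By \cite{FS}, $\fZ_n$ acts on every smooth $\Lambda$-representation of $\GL_n(K)$. We denote normalized parabolic induction by $\times$, and we allow blocks of size zero.

\begin{theorem}\label{thm2}
Write $d=m_1+\dots+m_j+n$. Let $\Gamma'_k$ be a direct summand of $\Gamma_{m_k}$, and let $Q'$ be a finitely generated projective $\Lambda$-representation of $\GL_n(K)$. Let $\fZ_n$ act on
\[
Q:=\Gamma'_1\times\dots\times\Gamma'_j\times Q'
\]
through $Q'$. If $x\in\fZ_n[W^r]$ satisfies $xA_r=0$ on $\cV_n^{\otimes r}$, then $x\,\lambda_{r,j}=0$ on $T^rQ$. In particular, on $Q$ we have $\lambda_{r,j}=0$ for $r>n$, and
\[
a^{\otimes n}\,\lambda_{n,j}=\det(a\,|\,\cV_n)\,\lambda_{n,j}\qquad\text{for all }a\in\Lambda[W].
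\]
\end{theorem}

These identities hold over $\fZ_n$, so they survive any extension of scalars. They are analogous to the relation between Whittaker coefficients and singular support in the geometric Langlands program \cite{AG,Ly}; see \cite{GLR} for automorphic functions.

The second result is $\ell$-adic. We say that an irreducible $\Ql$-representation is \emph{in general position} if its Zelevinsky segments lie on pairwise distinct lines $\{\pi_0\nu^k\}_{k\in\mathbb Z}$.

\begin{theorem}\label{thm3}
Let $\pi$ be in general position. There is a $G\times W^r$-equivariant map
\[
\varepsilon:H_r^{2rj}(\pi)\longrightarrow\pi\otimes\End\bigl(\sigma(\pi)^{\otimes r}\bigr),
\]
where $W^r$ acts on the target by left multiplication, such that
\[
\varepsilon(\lambda_\pi(v))=v\otimes A_r\bigl(L(\pi)^j\bigr)^{\otimes r}\qquad\text{for all }v\in\pi.
\]
\end{theorem}

\emph{Organization of the paper.} Section 2 proves Theorem \ref{thm2} and the implication i)$\Rightarrow$ii). Section 3 proves Theorem \ref{thm3} and the converse implication. The geometric properties of $L$ are established in Appendix A. The representation theory is collected in Appendix B.

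\section{Vanishing on projective representations}

\subsection{A factorization and its consequences}

We use the following results of Fargues and Scholze. For $\GL_n$ they require no condition on $\ell$.

\begin{fact}[{\cite[IX.2.2, IX.7.3, IX.7.4, X.0.1]{FS}}]\label{spectral}
Perfect complexes on the stack of $n$-dimensional representations of $W$ act on the compact objects of $D(\Bun_n)$. The bundles $\cV_n$ and $\cV_n^\vee$ act as $T$ and $T'$, compatibly with the actions of Weil groups and of permutations on tensor products. The functors $T$ and $T'$ preserve universally locally acyclic (ULA) objects. The ring $\fZ_n$ acts on an irreducible $C$-representation $\pi$ by evaluation at $\sigma(\pi)$.
\end{fact}

For $C=\Fl$, the last assertion follows from the $\ell$-adic one by Fact \ref{classif} ii).

\subsubsection{Proof of Theorem \ref{thm2}}

Put $\cA=\Gamma_1'\times\dots\times\Gamma_j'$. In \ref{leibsec}, the product $\times$ is extended to sheaves, and Lemma \ref{leibniz} provides triangles
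\begin{equation}\label{tri}
\cA\times T\cB\xrightarrow{\ \iota\ }T(\cA\times\cB)\longrightarrow T\cA\times\cB\xrightarrow{+1}
\end{equation}
compatible with $L$. If $L^a$ and $L^b$ vanish on the outer terms of such a triangle, then $L^{a+b}$ vanishes on the middle term. By Proposition \ref{whit}, $L$ vanishes on each $T\Gamma_k'$. Hence $L^j=0$ on $T\cA$. It follows that, for every $\cB$, the operator $L^j$ on $T(\cA\times\cB)$ factors through $\iota$.

Let $\iota_r:\cA\times T^rQ'\to T^rQ$ be the iterate of $\iota$, so that $\iota_r=T(\iota_{r-1})\circ\iota$. We claim that
\[
L_1^j\cdots L_r^j=\iota_r\circ f_r\quad\text{for some } f_r:T^rQ\to\cA\times T^rQ'[2rj].
\]
Assume this for $r-1$. By naturality of $L$,
\[
L_1^j\cdots L_r^j=L^j\circ T(\iota_{r-1})\circ T(f_{r-1})=T(\iota_{r-1})\circ L^j\circ T(f_{r-1}).
\]
The last $L^j$ acts on $T(\cA\times T^{r-1}Q')$, so it factors through $\iota$. This proves the claim.

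The map $\iota_r$ is functorial in $Q'$, and it is $W^r\rtimes\fS_r$-equivariant by Lemma \ref{iter}. Therefore
\[
x\,\lambda_{r,j}=\iota_r\circ(\mathrm{id}_\cA\times xA_r)\circ f_r .
\]
By Fact \ref{spectral}, $xA_r$ is zero on $T^rQ'$. This gives the first assertion. The other two follow because $A_r$ factors through $\bigwedge^r\cV_n$. \qed

\subsection{Proof that i) implies ii)}\label{upper}

Put $n=\dim S_j(\pi)$ and $\boldsymbol\tau=\tau_1\otimes\dots\otimes\tau_r$. Lemma \ref{proj} gives a finitely generated projective representation $Q$, of the form considered in Theorem \ref{thm2}, with two properties. The space $\Hom_G(Q,\pi)$ is non-zero and finite-dimensional. The only generalized eigencharacter of $\fZ_n$ on it is evaluation at $S_j(\pi)$.

Let $\phi:M_{r,j}\to\pi\otimes\boldsymbol\tau$ be a non-zero equivariant map, and write $\lambda$ for $\lambda_{C_c^\infty(G,\Lambda)}$. The image of $\lambda$ generates $M_{r,j}$, so the image $Y$ of $\phi\lambda$ is non-zero. Then $Y\otimes_\Lambda C$ is a non-zero sum of copies of $\pi$. Hence
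\[
\Hom_G(Q,Y)\otimes_\Lambda C=\Hom_G(Q,Y\otimes_\Lambda C)\ne0 .
\]
By projectivity, there is $v:Q\to C_c^\infty(G,\Lambda)$ such that
\[
y:=\phi\lambda v\in\Hom_G(Q,\pi)\otimes\boldsymbol\tau
\]
is non-zero. Again by projectivity, adjunction identifies $\Hom_G(Q,H_r^{2rj}(\Pi))$ with $\Hom(T^rQ,T^r\Pi[2rj])$. Under this identification, $\lambda v$ becomes $T^r(v)\circ\lambda_{r,j}$. Theorem \ref{thm2} therefore gives
\begin{equation}\label{kill}
xy=0\quad\text{for all }x\in\fZ_n[W^r]\text{ such that }xA_r=0\text{ on }\cV_n^{\otimes r}.
\end{equation}

Suppose that ii) fails for $\tau$. The set $I=\{i:\tau_i\simeq\tau\}$ then has cardinality $k>\dim S_j(\pi)[\tau]$. By the density theorem, there is $a\in\Lambda[W]$ which acts by a non-zero scalar on $\tau$ and by zero on the other constituents of $S_j(\pi)$. Let $a_I\in\Lambda[W^r]$ have component $a$ at the places in $I$, and $1$ elsewhere. Let $P\in\fZ_n[X]$ be the characteristic polynomial of $\bigwedge^ka$ on $\bigwedge^k\cV_n$; it is $1$ if $k>n$.

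We can write $A_r=A_IB$, where $A_I$ is the antisymmetrizer of $I$ and $B\in\mathbb Z[\fS_r]$. The operator $A_I$ factors through the $a_I$-equivariant map
\[
\textstyle\bigwedge^k\cV_n\otimes\cV_n^{\otimes(r-k)}\longrightarrow\cV_n^{\otimes r}.
\]
So $P(a_I)A_r=0$ by Cayley--Hamilton, and $P(a_I)y=0$ by (\ref{kill}).

On the other hand, $a$ has rank less than $k$ on $S_j(\pi)$. Hence $P$ specializes at $S_j(\pi)$ to a power of $X$. Since $a_I$ is a non-zero scalar on $\boldsymbol\tau$, the operator $P(a_I)$ is invertible on $\Hom_G(Q,\pi)\otimes\boldsymbol\tau$. Thus $y=0$, a contradiction. \qed

\medskip
If $r>n$, then $\lambda v=0$ for every $v$, by Theorem \ref{thm2}. These elements generate $\Hom_G(Q,M_{r,j})$ over $\Lambda[W^r]$, so that module is zero. Hence $\pi$ is not a subquotient of $M_{r,j}$. This is the last assertion of the corollary, whose other assertions follow directly from Theorem \ref{thm1}.

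\section{The Drinfeld tower and non-vanishing}

In \ref{lines} and \ref{hard}, the coefficients are $\Ql$.

\subsection{Multiplicity-free parameters}\label{lines}

Fix a Frobenius element $\Phi\in W$ and a tame character $t_\ell$ of inertia. A continuous homomorphism from $W$ to the units of a finite-dimensional $\Ql$-algebra can be written uniquely as
\[
\Phi^k\gamma\longmapsto(\Phi^k\gamma)^{\rm ss}\,u^k\exp(t_\ell(\gamma)N)\qquad(\gamma\text{ in inertia}),
\]
by \cite[\S8]{De}. Here $w\mapsto w^{\rm ss}$ is smooth and semisimple, $N$ is nilpotent and sends the $\tau$-isotypic part to the $\tau(1)$-isotypic part, and $u$ is unipotent and commutes with both. These elements lie in the span of the image of $W$, so they commute with all equivariant maps.

Let $\sigma$ be a multiplicity-free semisimple representation of $W$ of dimension $d$. Let $\Sigma$ be its set of constituents and $\mathfrak p\subset\fZ_d[1/\ell]$ its maximal ideal; here we restrict to the connected component of $\sigma$. Denote by $\cC_\sigma$ the category of compact ULA objects of $D(\Bun_d)$ that are killed by a power of $\mathfrak p$. Its Hom spaces are finite-dimensional, and it is stable under $T$, $T'$ and direct summands. It contains the finite length representations of $G$ whose constituents have semisimple parameter $\sigma$.

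Take the tensor category generated by $\cV_d$ and $\cV_d^\vee$, complete its Hom modules at $\mathfrak p$, and add images of idempotents. The resulting category acts on $\cC_\sigma$ by Fact \ref{spectral}. Its objects and morphisms are compatible systems of vector bundles and maps modulo the powers of $\mathfrak p$, because invariants under $\GL_d$ are exact in characteristic zero.

Apply the decomposition above to the algebras $\End(\cV_d)/\mathfrak p^k$. Every point above $\mathfrak p$ has semisimplification $\sigma$. So for the action of the $w^{\rm ss}$ we get
\[
\cV_d=\bigoplus_{\tau\in\Sigma}\cL_\tau\otimes\tau ,
\]
where the $\cL_\tau$ are \emph{line bundles}. For $c=\sum c_\tau e_\tau\in\mathbb Z^\Sigma$, we thus obtain commuting autoequivalences $\cL^c=\bigotimes\cL_\tau^{c_\tau}$ of $\cC_\sigma$, with
\begin{equation}\label{dec}
T=\bigoplus_\tau\cL_\tau\otimes\tau,\qquad T'=\bigoplus_\tau\cL_\tau^{-1}\otimes\tau^\vee .
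\end{equation}
Each $\cL_\tau$ raises by one the degree of the bundles on which a sheaf is supported.

Let $\Sigma'$ be the set of $\tau\in\Sigma$ with $\tau(-1)\in\Sigma$. For $\tau\in\Sigma'$, we identify the spaces of $\tau$ and $\tau(-1)$, and we put $\alpha_\tau=e_{\tau(-1)}-e_\tau$. The $\alpha_\tau$ are linearly independent. Let $R$ be the lattice and $R^+$ the monoid that they generate, and let $|c|$ be the sum of the coordinates of $c\in R$ in this basis.

Since $L:T\to T(1)[2]$ is equivariant, it is the sum over $\tau\in\Sigma'$ of maps $\xi_\tau\otimes\mathrm{id}$, with
\[
\xi_\tau:\cL_\tau\to\cL_{\tau(-1)}[2],\qquad\text{or equivalently}\qquad\xi_\tau:1\to\cL^{\alpha_\tau}[2].
\]
By Lemma \ref{central}, $\xi_\tau$ commutes with $T$: its value on $T\cF$ is $T$ applied to its value on $\cF$. Taking isotypic parts, it commutes with each $\cL_{\tau'}$, hence with their inverses, hence with all $\cL^c$. In particular the $\xi_\tau$ commute with each other. So each $c\in R^+$ gives a monomial $\xi^c:1\to\cL^c[2|c|]$.

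\begin{lemma}\label{prod}
Suppose that $\sigma=\sigma'\oplus\sigma''$, that $\cA\in\cC_{\sigma'}$ and $\cB\in\cC_{\sigma''}$, and that $\cA\times\cB\in\cC_\sigma$. Then for $c=(c',c'')$ we have
\[
\cL^c(\cA\times\cB)\simeq\cL^{c'}\cA\times\cL^{c''}\cB .
\]
If $\tau$ and $\tau(-1)$ both occur in $\sigma'$, these isomorphisms identify the map $\xi_\tau$ on $\cL_\tau(\cA\times\cB)$ with $\xi_\tau\times\mathrm{id}_\cB$.
\end{lemma}

\begin{proof}
By induction it is enough to treat $c=\pm e_\tau$. Take the multiplicity space of $\tau$, respectively $\tau^\vee$, in the triangles of Lemma \ref{leibniz}. Since $\tau$ occurs in only one of $\sigma'$ and $\sigma''$, one outer term vanishes. The last assertion holds because the first triangle is compatible with $L$.
\end{proof}

\subsection{A hard Lefschetz property}\label{hard}

Let $\pi_0$ be supercuspidal. Put $\pi_i=\pi_0\nu^{-i}$ and $\eta_i=\sigma(\pi_i)$. Consider the segment $\Delta=(\pi_{s-1},\dots,\pi_0)$, of total size $n$. For $0\le i<s$, let
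\[
v_i:=Z\bigl((\pi_i,\dots,\pi_0)+(\pi_{i+1})+\dots+(\pi_{s-1})\bigr).
\]
Thus $v_0$ is the generalized Steinberg representation and $v_{s-1}=Z(\Delta)$.

We view a representation $\rho$ of the unit group of the division algebra $\End(\cO(-1/n))$ as a sheaf extended by zero from the stratum of $\cO(-1/n)$. A bundle containing $\cO(-1/n)$ with colength one is trivial. So $T\rho$ is a complex of representations of $\GL_n(K)$. It is the compactly supported cohomology of Drinfeld's symmetric space with coefficients in $\rho$, shifted by $n-1$ and twisted by $\frac{n-1}2$. In these terms, the known $\ell$-adic results read as follows.

\begin{fact}\label{drinfeld}
Let $\rho$ correspond to $v_0$ under Jacquet--Langlands.
\begin{enumerate}
\item[i)] One has $\cH^i(T\rho)\simeq v_i\otimes\eta_i$ for $0\le i<s$, and the other cohomology groups vanish {\rm(\cite{Bo}; see \cite[\S4.1]{D2})}.
\item[ii)] The operator $L^{s-1}$ is non-zero on $T\rho$ {\rm(\cite{D3}, applied to $Z(\Delta)$)}.
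\item[iii)] For $0<i<s$, the space $\Ext^1(v_{i-1},v_i)$ is a line {\rm\cite[\S2.1]{D2}}. The non-split extension is
\[
Z\bigl((\pi_i)+\dots+(\pi_{s-1})\bigr)\times Z\bigl((\pi_{i-1},\dots,\pi_0)\bigr)
\]
{\rm\cite[\S2]{Ze}}.
\end{enumerate}
\end{fact}

\begin{prop}\label{iso}
Let $\pi$ be in general position, and take $\sigma=\sigma(\pi)$. For every $c\in R^+$, the map
\[
\xi^c:\pi\longrightarrow(\cL^c\pi)|_1\,[2|c|]
\]
is an isomorphism.
\end{prop}

\begin{proof}
It suffices to show that, for $c\in R^+$ and $\tau\in\Sigma'$, the cone of
\begin{equation}\label{step}
\xi_\tau:\cL^c\pi\longrightarrow\cL^{c+\alpha_\tau}\pi[2]
\end{equation}
has zero stalk at the trivial bundle.

Since $\pi$ is in general position, $\tau$ and $\tau(-1)$ belong to the same segment $\Delta$. With the notation above, write $\tau=\eta_{i-1}$. Also $\pi$ is the product of the representations attached to its segments, taken in any order. So we may write $\pi=Z(\Delta)\times\pi''$.

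By Fact \ref{drinfeld} i), we have $\cL_{\eta_k}\rho\simeq v_k[-k]$ for all $k$. Thus the value of $\xi_\tau$ on $\rho$ is a class in $\Ext^1(v_{i-1},v_i)$. This class is non-zero by ii), since $L^{s-1}$ is the composite of the $\xi_{\eta_k}$. By iii), its cone is a shift of a product $\kappa\times\kappa'$ with
\[
\sigma(\kappa)=\eta_i\oplus\dots\oplus\eta_{s-1}.
\]

We now apply Lemma \ref{prod}, ignoring shifts. It gives $\cL_{\eta_{s-1}}^{-1}\pi\simeq\rho\times\pi''$. It also shows that the cone of $\xi_\tau$ on $\cL_\tau(\rho\times\pi'')$ is $\kappa\times(\kappa'\times\pi'')$. Since $\xi_\tau$ commutes with the line bundles, the cone of (\ref{step}) is
\[
\cL^{b}\bigl(\kappa\times(\kappa'\times\pi'')\bigr)\simeq\cL^{b'}\kappa\times\cL^{b''}(\kappa'\times\pi''),
\qquad b=c+e_{\eta_{s-1}}-e_{\eta_{i-1}} .
\]

The sheaf $\cL^{b'}\kappa$ is supported on bundles of degree $b_{\eta_i}+\dots+b_{\eta_{s-1}}$. This degree is $1$ plus the coefficient of $\alpha_\tau$ in $c$, so it is positive. The trivial bundle has no subbundle of positive degree. By base change, the stalk of the product at the trivial bundle is therefore zero.
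\end{proof}

\subsubsection{Proof of Theorem \ref{thm3}}

Consider the bigraded representation of $G$
\[
E=\bigoplus_{c\in R,\ k\in\mathbb Z}\cH^k\bigl((\cL^c\pi)|_1\bigr).
\]
With respect to (\ref{dec}), the operators $L$, $N$ and $u$ have matrix entries $\xi_\tau$, $N_\tau$ and $u_\tau$. These entries act on $E$ with bidegrees $(\alpha_\tau,2)$, $(-\alpha_\tau,0)$ and $(0,0)$ respectively. The $N_\tau$ and $u_\tau$ are morphisms of line bundles, so they too commute with the $\cL^c$. Hence all these operators commute on $E$.

Invert the $\xi_\tau$. By Proposition \ref{iso},
\[
E[\xi^{-1}]=\bigoplus_{c\in R}\xi^c\,\pi ,
\]
which is concentrated in the bidegrees $(c,2|c|)$. So $N_\tau$ acts on it by zero. The operator $u_\tau$ is a unipotent automorphism of each irreducible summand, so it is the identity.

Setting all $\xi_\tau$ equal to $1$ gives a $G$-map $\varepsilon_0:E\to\pi$. It is the identity in bidegree $(0,0)$, and it satisfies
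\[
\varepsilon_0\xi_\tau=\varepsilon_0,\qquad\varepsilon_0N_\tau=0,\qquad\varepsilon_0u_\tau=\varepsilon_0 .
\]
Extend $\varepsilon_0$ by zero to the terms with $c\notin R$. The three relations still hold.

For $\mathbf a=(a_1,\dots,a_r)\in\Sigma^r$, put $e_{\mathbf a}=\sum e_{a_i}$ and $\sigma_{\mathbf a}=\bigotimes a_i$. By (\ref{dec}),
\[
H_r^*(\pi)=\bigoplus_{\mathbf a,\mathbf b\in\Sigma^r}
\cH^*\bigl((\cL^{e_{\mathbf b}-e_{\mathbf a}}\pi)|_1\bigr)\otimes\Hom(\sigma_{\mathbf a},\sigma_{\mathbf b}).
\]
Define $\varepsilon=\varepsilon_0\otimes\mathrm{id}$, with values in $\pi\otimes\End(\sigma^{\otimes r})$.

In this decomposition, the unit of adjunction is $v\mapsto v\otimes\mathrm{id}$. Permutations act by permuting the factors of $\sigma_{\mathbf b}$, because the $\cL_\tau$ are line bundles. By the three relations, $\varepsilon$ turns the action of $W^r$ into left multiplication by $\sigma^{\otimes r}$. It turns $L_i$ into left multiplication, in the $i$-th factor, by the sum of the identity maps $\tau\to\tau(-1)$ for $\tau\in\Sigma'$. Since $\pi$ is in general position, this sum is $L(\pi)$. The theorem follows. \qed

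\subsection{Specialization, and proof that ii) implies i)}

We make $C_c^\infty(G,\Lambda)$ an algebra by means of a Haar measure that gives volume $1$ to an open pro-$p$ subgroup. Let $J$ be the kernel of the equivariant surjection
\[
C_c^\infty(G,\Lambda)\otimes_\Lambda\Lambda[W^r]\longrightarrow M_{r,j},\qquad f\otimes w\longmapsto w\lambda(f).
\]
For a multisegment $\fm$, we use the notation $I(\fm)$, $\sigma(\fm)$ and $S_j(\fm)$ of \ref{multiseg}.

\begin{prop}\label{special}
For every multisegment $\fm$ of size $d$ over $C$, the elements of $J$ kill the subspace
\[
I(\fm)\otimes A_r\bigl(S_j(\fm)^{\otimes r}\bigr)\subset I(\fm)\otimes\sigma(\fm)^{\otimes r}.
\]
\end{prop}

\begin{proof}
Let $x=\sum_k f_k\otimes w_k\in J$.

\emph{First step: $C=\Ql$, in general position.} Here $I(\fm)=\pi$ is irreducible. For $v\in\pi$, apply the functoriality of $\lambda$ to the map $f\mapsto fv$. This gives $\sum w_k\lambda_\pi(f_kv)=0$. Applying the map $\varepsilon$ of Theorem \ref{thm3}, we get
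\[
\sum_k f_kv\otimes w_kA_r\bigl(L(\pi)^j\bigr)^{\otimes r}=0,
\]
which is the claim.

\emph{Second step: $C=\Ql$, in general.} Write $\fm=\Delta_1+\dots+\Delta_t$. Twist each $\Delta_i$ by the unramified character $z_i^{\mathrm{val}\circ\det}$, with $z_i\in\Ql^\times$. The twisted representations of $G$ and $W$ can be realized on spaces independent of $z=(z_i)$, with the subspace $S_j$ also independent of $z$. For fixed $v$ and $y\in A_r(S_j^{\otimes r})$, the vector $x(v\otimes y)$ is then a Laurent polynomial in $z$. General position excludes only countably many values for each ratio $z_i/z_k$. So by the first step, this polynomial vanishes on a Zariski dense set. Hence it vanishes at $z=1$.

\emph{Third step: $C=\Fl$.} Lift $\fm$ to an integral $\ell$-adic multisegment $\tilde\fm$, as in Fact \ref{classif} ii). There are stable lattices in $I(\tilde\fm)$ and $S_j(\tilde\fm)$ whose reductions are $I(\fm)$ and $S_j(\fm)$. Since $x$ has coefficients in $\Lambda$, the claim follows from the second step by reduction.
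\end{proof}

\subsubsection{End of the proof of Theorem \ref{thm1}}

Write $\pi=Z(\fm)$ and $S=S_j(\pi)=S_j(\fm)$. By ii), there are linearly independent vectors $y_i\in S[\tau_i]$ for $1\le i\le r$. Put
\[
y=A_r(y_1\otimes\dots\otimes y_r).
\]
The $r!$ terms of $y$ are linearly independent, and each lies in a tensor product of isotypic parts. So the component of $y$ in $\bigotimes_iS[\tau_i]$ is non-zero. Hence there is a $W^r$-map $g:S^{\otimes r}\to\tau_1\otimes\dots\otimes\tau_r$ with $g(y)\neq0$.

Let $\sum f_k\otimes w_k\in J$. By Proposition \ref{special}, the sum $\sum f_k\otimes w_ky$ is zero in $\End_C(I(\fm))\otimes S^{\otimes r}$. Since $\pi$ is a subquotient of $I(\fm)$, it is also zero in $\End_C(\pi)\otimes S^{\otimes r}$. So for any non-zero $v\in\pi$, the formula
\[
w\lambda(f)\longmapsto fv\otimes w\,g(y)
\]
defines an equivariant map $M_{r,j}\to\pi\otimes\tau_1\otimes\dots\otimes\tau_r$. Its image contains $v\otimes g(y)\neq0$. \qed

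\appendix

\section{Properties of the Lefschetz operator}

The category $D(\Bun_d)$ is the category $D_{\rm lis}(\Bun_d,\Lambda)$ of \cite{FS}. On auxiliary stacks we use the six-functor formalism with $\Lambda$-coefficients that is derived from \cite{Sc} and used in \cite{HHS}. It satisfies excision and agrees with $D_{\rm lis}$ on $\Bun_d$.

\subsection{Permuting the legs}

Let $X=\mathrm{Div}^1$. The functor $T^r$ first takes values in sheaves on $\Bun_d\times X^r$. Its values lie in the full subcategory of $W^r$-equivariant objects of $D(\Bun_d)$ \cite[IX.2]{FS}. The underlying object is the fibre at any geometric point of $X^r$.

Up to shift and twist, the kernel of $T^r$ is the direct image $\cK_d$ of the constant sheaf under the map which forgets the intermediate terms of a chain $\cE_0\subset\dots\subset\cE_r$. A shift of $\cK_d$ is ULA and relatively perverse over $X^r$. Morphisms between such sheaves, on the Beilinson--Drinfeld Grassmannian or an open part of it, are determined by their restriction to the locus of distinct legs; see \cite[VI.9.3]{FS}, whose proof is local. On that locus the modifications are independent, and $\fS_r$ acts by permuting them.

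\begin{lemma}\label{central}
If $s\in\fS_2$ is the transposition, then $sL_1=L_2s$ on $T^2\cF$, as morphisms in $D(\Bun_d)$.
\end{lemma}

\begin{proof}
Both sides are defined over $X^2$, so we may compare them at any geometric point. We choose one with distinct legs. There, $s$ identifies the line bundles defining $L_1$ and $L_2$.
\end{proof}

\subsection{Parabolic induction}\label{leibsec}

Let $d=d_1+d_2$. The stack of exact sequences $0\to\cE'\to\cE\to\cE''\to0$, with $\cE'$ and $\cE''$ of ranks $d_1$ and $d_2$, maps to $\Bun_d$ by $\mathsf p$ and to $\Bun_{d_1}\times\Bun_{d_2}$ by $\mathsf q$. We put
\[
\cA\times\cB:=\mathsf p_!\bigl(\mathsf q^*(\cA\nu^{d_2/2}\boxtimes\cB\nu^{-d_1/2})[d_1\deg\cE''-d_2\deg\cE']\bigr).
\]
This is the Eisenstein functor of \cite{HHS}. An extension of trivial bundles is trivial, so on representations this is normalized parabolic induction.

The next lemma is the minuscule case of a standard filtration; compare \cite{BG,Ha}. We give the proof because we need its compatibility with $L$.

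\begin{lemma}\label{leibniz}
There are functorial $W$-equivariant distinguished triangles
\begin{gather*}
\cA\times T\cB\xrightarrow{\ \iota\ }T(\cA\times\cB)\longrightarrow T\cA\times\cB\xrightarrow{+1},\\
T'\cA\times\cB\longrightarrow T'(\cA\times\cB)\longrightarrow\cA\times T'\cB\xrightarrow{+1}.
\end{gather*}
The first one is compatible with the Lefschetz operators on its three terms.
\end{lemma}

\begin{proof}
By base change, $T(\cA\times\cB)$ is a direct image with compact supports from the stack of triples $\cE_0'\subset\cE_0\subset\cE$. Here $\cE_0'$ is a subbundle of $\cE_0$ of rank $d_1$. We apply excision, according to whether $\cE_0'$ remains a subbundle of $\cE$.

On the open part where it does, a modification of $\cE_0$ is the same as a modification of $\cE_0/\cE_0'$, and the two have the same cokernel. This part contributes $\cA\times T\cB$. The normalizations match. The kernel of $T$ in rank $d$ has an extra $[d_1](d_1/2)$, the shift in the definition of $\times$ contributes $[-d_1]$, and commuting $T$ with $\nu^{-d_1/2}$ contributes $(-d_1/2)$.

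On the closed complement, $\cE$ is the pushout of $\cE_0$ along a modification $\cE_0'\subset\cE'$, again with the same cokernel. Given $\cE_0'\subset\cE'\subset\cE$, the choices of $\cE_0$ are the extensions to $\cE$ of the map $\cE'\to\cE'/\cE_0'$. They form an affine space of dimension $d_2$, along which the sheaf is constant. This gives a factor $[-2d_2](-d_2)$. It cancels the three contributions $[d_2](d_2/2)$, $[d_2]$ and $(d_2/2)$, which arise as before. So this part contributes $T\cA\times\cB$.

Cup product with the Chern class of the cokernel commutes with the excision triangle. On each piece it is the Lefschetz operator of the factor being modified.

The second triangle is obtained in the same way from the triples $(\cE'\subset\cE\supset\cE_0)$. The open part is now the one where $\cE'\not\subset\cE_0$, and the closed part has affine fibres of dimension $d_1$.
\end{proof}

\begin{lemma}\label{iter}
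The iterate $\iota_r:\cA\times T^r\cB\to T^r(\cA\times\cB)$ of $\iota$ is $W^r\rtimes\fS_r$-equivariant.
\end{lemma}

\begin{proof}
It is defined over $X^r$, so it is $W^r$-equivariant. Consider the stack of triples $\cE_0'\subset\cE_0\subset\cE_r$ over $X^r$, where $\cE_0\subset\cE_r$ is a modification at the $r$ legs. Let $Y$ be the open substack on which $\cE_0'$ remains a subbundle of $\cE_r$. It is stable under $\fS_r$.

Over $Y$, chains from $\cE_0$ to $\cE_r$ are the same as chains from $\cE_0/\cE_0'$ to $\cE_r/\cE_0'$. So the pullbacks of $\cK_d$ and $\cK_{d_2}$ to $Y$ are identified, and $\iota_r$ is induced by the open immersion of $Y$. This identification visibly commutes with $\fS_r$ where the legs are distinct. Hence it does so everywhere.
\end{proof}

\subsection{The Gelfand--Graev representation}

Fix a non-trivial smooth character $\psi:K\to\Lambda^\times$. Let $U\subset\GL_m(K)$ be the upper unitriangular group. Then $\Gamma_m$ is compactly induced from the character $(u_{ik})\mapsto\psi(\sum u_{k,k+1})$ of $U$. The argument below follows the pattern of the geometric Casselman--Shalika formula \cite{FGV}. The local system on the affine line that appears in it is Ramero's; see \cite{AL}.

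\begin{prop}\label{whit}
The morphism $L:T\Gamma_m\to T\Gamma_m[2]$ is zero in $D(\Bun_m)$.
\end{prop}

\begin{proof}
Fix a geometric point $x$ of $X$. The stack $[*/U]$ classifies bundles $\cE_0$ with a complete flag $F_\bullet\cE_0$ whose graded pieces are identified with $\cO$. Let $\beta_k$ be the $K$-torsor of splittings of $F_{k+1}\cE_0/F_{k-1}\cE_0$. Then $\Gamma_m$ is the direct image with compact supports of the rank one local system
\[
\Psi=\bigotimes_{k=1}^{m-1}\psi(\beta_k).
\]
So, up to shift and twist, $T\Gamma_m$ is the direct image with compact supports of $\Psi$ from the stack $Y=[\mathbb P^{m-1}/U]$ of modifications $\cE_0\subset\cE$ at $x$.

Let $F_k\cE$ be the saturation of $F_k\cE_0$ in $\cE$. For $1\le i\le m$, let $Y_i\subset Y$ be the Schubert cell on which the $i$-th graded piece of $F_\bullet\cE$ is $\cO(x)$ and the others are $\cO$. The cell $Y_m$ is open. The map $Y_i\to\Bun_m$ factors through the stack $B_i$ of flagged bundles with these graded pieces. We claim that for $i<m$, the direct image with compact supports of $\Psi$ along $Y_i\to B_i$ vanishes.

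This can be checked $v$-locally on $B_i$. There, $Y_i$ is the affine space $\mathbb A^{m-i}$ of extensions to $\cE/F_{i-1}\cE$ of the map
\[
F_i\cE/F_{i-1}\cE=\cO(x)\longrightarrow\cO(x)/\cO .
\]
The flagged bundles $F_i\cE_0$ and $\cE_0/F_i\cE_0=\cE/F_i\cE$ are constant on this affine space. Hence so is $\beta_k$ for $k\neq i$.

Locally, we may split $F_{i+1}\cE/F_{i-1}\cE=\cO(x)\oplus\cO$. Let $t$ be the value of the extended map on the generator of $\cO$. This is an affine coordinate on $\mathbb A^{m-i}$, and $\beta_i$ is the torsor of sections of $\cO(x)$ with image $-t$ in $\cO(x)/\cO$. Thus $\beta_i$ is pulled back from the $K$-torsor
\[
\mathrm{BC}(\cO(x))\longrightarrow\mathbb A^1,
\]
where $\mathrm{BC}$ denotes the Banach--Colmez space of sections.

The space $\mathrm{BC}(\cO(x))$ is a perfectoid open disc \cite[II.2.2]{FS}. Its compactly supported cohomology is $\Lambda(-1)[-2]$, and $K$ acts trivially on it because the trace map is invariant. Since $\psi$ is non-trivial on a pro-$p$ subgroup of $K$, we get
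\[
R\Gamma_c(\mathbb A^1,\psi(\beta_i))=0 .
\]
The claim follows by base change and the projection formula.

By excision, $T\Gamma_m$ is therefore the direct image from $Y_m$ alone, and $L$ acts on it through the restriction of the Chern class to $Y_m$. On $Y_m$, the line bundle $\cE/\cE_0$ is the constant line $\cO(x)/\cO$. Hence $L=0$.
\end{proof}

\section{Multisegments and projective representations}

\subsection{The classification}\label{multiseg}

A \emph{segment} over $C$ is a sequence $\Delta=(\pi_0\nu^a,\dots,\pi_0\nu^b)$, where $\pi_0$ is an irreducible supercuspidal representation of some $\GL_g(K)$. We write $Z(\Delta)$ for its Zelevinsky representation, and $\Delta^-$ for the segment obtained by deleting the last term. Let
\[
\sigma(\Delta)=\bigoplus_{k=a}^b\sigma(\pi_0)(k).
\]
We equip it with the operator $L$ that maps the $k$-th summand identically onto the $(k-1)$-st and kills the $a$-th.

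For a multisegment $\fm=\Delta_1+\dots+\Delta_t$, we define $\sigma(\fm)$, $L$ and $S_j(\fm)$ by taking direct sums. We put
\[
I(\fm)=Z(\Delta_1)\times\dots\times Z(\Delta_t).
\]
Let $\fm_k$ be obtained by applying $\Delta\mapsto\Delta^-$ to every segment $k$ times. Let $m_k$ be the difference between the sizes of $\fm_{k-1}$ and $\fm_k$. By construction,
\begin{equation}\label{Sj}
S_j(\fm)=\sigma(\fm_j).
\end{equation}
Derivatives are taken in the sense of Bernstein and Zelevinsky: one takes a normalized Jacquet module, then the Whittaker coinvariants of its last block.

\begin{fact}[\cite{Ze}, {\cite[V]{V2}}, {\cite[\S\S7, 9]{MS}}]\label{classif}
\leavevmode
\begin{enumerate}
\item[i)] The derivative of order $m_k$ of $I(\fm_{k-1})$ is $I(\fm_k)$. Exactly one irreducible subquotient $Z(\fm)$ of $I(\fm)$ survives all these successive derivatives. The map $\fm\mapsto Z(\fm)$ is a bijection onto the classes of irreducible representations.
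\item[ii)] A supercuspidal $\Fl$-representation $\pi_0$ has an integral lift $\tilde\pi_0$. If $\tilde\Delta$ is the corresponding lift of a segment $\Delta$, then $Z(\tilde\Delta)$ is integral, with reduction $Z(\Delta)$. Moreover $\sigma(\tilde\pi_0)$ has reduction $\sigma(\pi_0)$ {\rm(\cite{V3}, \cite[Th\'eor\`eme 1]{D1})}.
\end{enumerate}
\end{fact}

For $\pi=Z(\fm)$, we set $(\sigma(\pi),L(\pi))=(\sigma(\fm),L)$. Up to transposing the nilpotent operator, this is the correspondence of \cite{V3} in Zelevinsky's normalization. The constituents of $(S_j/S_{j+1})(j)$ are the parameters of the last terms of the segments of length greater than $j$. So the $S_j(\pi)$ determine $\fm$.

\subsection{A projective representation adapted to $\pi$}

\begin{fact}\label{helm}
\leavevmode
\begin{enumerate}
\item[i)] The parts of $\Gamma_m$ of bounded depth are direct summands, and they are projective and finitely generated {\rm\cite{He,DHKM}}.
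\item[ii)] For general linear groups over $\Lambda$, parabolic induction is left adjoint to the Jacquet functor of the opposite parabolic {\rm\cite{D6}}. In particular, it preserves finitely generated projective representations.
\end{enumerate}
\end{fact}

\begin{lemma}\label{proj}
Let $\pi=Z(\fm)$, let $j\ge0$, and put $n=\dim S_j(\pi)$. There is a finitely generated projective representation
\[
Q=\Gamma_1'\times\dots\times\Gamma'_j\times Q'
\]
as in Theorem \ref{thm2} such that $\Hom_G(Q,\pi)$ is non-zero and finite-dimensional, and the only generalized eigencharacter of $\fZ_n$ on it is evaluation at $S_j(\pi)$.
\end{lemma}

\begin{proof}
Let $\mathsf r(\pi)$ be the normalized Jacquet module of $\pi$ for the standard parabolic with blocks $(n,m_j,\dots,m_1)$. It has finite length. Call an irreducible subquotient
\[
\pi'\otimes\kappa_j\otimes\dots\otimes\kappa_1
\]
of $\mathsf r(\pi)$ \emph{relevant} if all the $\kappa_k$ are generic. By Fact \ref{classif} i) and the exactness of derivatives, relevant subquotients exist, and for each of them $\pi'$ is a subquotient of $I(\fm_j)$. Hence $\sigma(\pi')=S_j(\pi)$ by (\ref{Sj}).

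Fix one relevant subquotient. Take for $Q'$ the compact induction of the trivial character of an open pro-$p$ subgroup that fixes a non-zero vector of $\pi'$. Take for $\Gamma'_k$ the part of $\Gamma_{m_k}$ of depth at most that of $\kappa_k$. By Fact \ref{helm}, $Q$ is projective and finitely generated, and
\[
\Hom_G(Q,\pi)=\Hom\bigl(Q'\otimes\Gamma_j'\otimes\dots\otimes\Gamma_1',\ \mathsf r(\pi)\bigr).
\]
The right-hand side is exact in $\mathsf r(\pi)$. An irreducible representation receives a non-zero map from $\Gamma_m$ if and only if it is generic. So only relevant subquotients contribute, and the chosen one does. On each contribution, $\fZ_n$ acts by evaluation at $\sigma(\pi')=S_j(\pi)$, by Fact \ref{spectral}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} J.~Ansch\"utz and A.-C.~Le Bras, \emph{A Fourier transform for Banach--Colmez spaces}, arXiv:2111.11116.

\bibitem{AG} D.~Arinkin and D.~Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).

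\bibitem{Bo} P.~Boyer, \emph{Monodromie du faisceau pervers des cycles \'evanescents de quelques vari\'et\'es de Shimura simples}, Invent. Math. 177 (2009).

\bibitem{BG} A.~Braverman and D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).

\bibitem{D2} J.-F.~Dat, \emph{Th\'eorie de Lubin--Tate non-ab\'elienne et repr\'esentations elliptiques}, Invent. Math. 169 (2007).

\bibitem{D6} J.-F.~Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).

\bibitem{D1} J.-F.~Dat, \emph{Th\'eorie de Lubin--Tate non ab\'elienne $\ell$-enti\`ere}, Duke Math. J. 161 (2012); arXiv:1011.1887.

\bibitem{D3} J.-F.~Dat, \emph{Op\'erateur de Lefschetz sur les tours de Drinfeld et Lubin--Tate}, Compos. Math. 148 (2012).

\bibitem{D4} J.-F.~Dat, \emph{A geometric interpretation of the nilpotent part of local Langlands correspondence modulo $\ell$}, arXiv:1108.0808.

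\bibitem{D5} J.-F.~Dat, \emph{Lefschetz operator and local Langlands modulo $\ell$: the limit case}, Algebra Number Theory 8 (2014).

\bibitem{DHKM} J.-F.~Dat, D.~Helm, R.~Kurinczuk and G.~Moss, \emph{Local Langlands in families: the banal case}, preprint (2024).

\bibitem{De} P.~Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349 (1973).

\bibitem{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. 153 (2001).

\bibitem{GLR} D.~Gaitsgory, V.~Lafforgue and S.~Raskin, \emph{Tempered vs generic automorphic functions and the canonical filtration on automorphic functions}, arXiv:2603.26925.

\bibitem{Ha} L.~Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175.

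\bibitem{HHS} L.~Hamann, D.~Hansen and P.~Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.

\bibitem{HM} D.~Hansen and L.~Mann, \emph{The categorical local Langlands conjecture}, arXiv:2606.00983.

\bibitem{He} D.~Helm, \emph{Whittaker models and the integral Bernstein center for $\GL_n$}, Duke Math. J. 165 (2016).

\bibitem{Ly} S.~Lysenko, \emph{Fourier coefficients and a filtration on $\mathrm{Shv}(\Bun_G)$}, preprint (2022).

\bibitem{MS} A.~M\'inguez and V.~S\'echerre, \emph{Repr\'esentations lisses modulo $\ell$ de $\GL_m(D)$}, Duke Math. J. 163 (2014).

\bibitem{Sc} P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, preprint (2025).

\bibitem{V2} M.-F.~Vign\'eras, \emph{Induced $R$-representations of $p$-adic reductive groups}, Selecta Math. 4 (1998).

\bibitem{V3} M.-F.~Vign\'eras, \emph{Correspondance de Langlands semi-simple pour $\GL(n,F)$ modulo $\ell\neq p$}, Invent. Math. 144 (2001).

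\bibitem{Ze} A.~Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup. 13 (1980).

\bibitem{Zo} K.~Zou, \emph{Categorical local Langlands for $\GL_n$ for parameters of Langlands--Shahidi type with integral coefficients}, arXiv:2504.06499.

\end{thebibliography}

\end{document}
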